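\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb,amsmath,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}

\title{Universality classes for the critical barrier in particle systems for the supercooled Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

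\begin{document}
\maketitle

\begin{abstract}
We study a barrier on the integers which advances by absorbing the particles of a lattice gas, at the critical density where the associated supercooled Stefan problem explodes instantly. Its scaling limit is known for independent nearest-neighbour walks and for independent Brownian particles. We determine the limit for a class of interacting systems which contains the symmetric exclusion and zero-range processes, allowing jumps of unbounded range. If the jumps have finite variance, the barrier grows like $t^{2/3}$ and the limit is always the process of Dembo and Tsai, with the interaction entering through one explicit constant. If the jumps have tail index $\alpha\in(1,2)$, the barrier grows like $t^{2/(2\alpha-1)}$ and the limit is a new process. Its inverse is a fractional integral of the value function of an optimal stopping problem whose reward is a Brownian path. These limits have a phase transition at $\alpha=3/2$: they move only by jumps exactly when $\alpha\le3/2$, and their range has Hausdorff dimension $\min\{1,\alpha-1/2\}$. We also obtain the limit throughout the critical window, and the law of the explosion time just above criticality.
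\end{abstract}

\tableofcontents

\section{Introduction}

An aggregate fills a half-line and is fed by a gas of randomly moving particles. Each particle that lands on the aggregate is absorbed and lengthens it by an amount $a>0$. The edge of the aggregate, called the barrier, may then pass over further particles, which are absorbed in turn. For a gas of density $\rho$ the model is critical when $a\rho=1$.

We work with the following lattice version. Fix a symmetric probability distribution $p$ on $\Z\setminus\{0\}$, a rate function $c(j,k)$, and a law $\nu$ on the non-negative integers. At time zero the sites $x\ge1$ hold independent numbers of particles with law $\nu$, and the other sites are empty. The aggregate at time $t$ is $(-\infty,\xi_t]$. Particles in the aggregate are absorbed: they never move again and do not interact with the others. Let $\zeta_t(x)$ be the number of non-absorbed particles at $x$, and let $A_t(x)$ be the number of particles, absorbed or not, in $(-\infty,x]$. The dynamics are
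\begin{align}
&\text{a particle jumps from $y$ to $z$ at rate } p(z-y)\,c(\zeta_t(y),\zeta_t(z)),\nonumber\\
&\zeta_t(x)=0\quad\text{for }x\le\xi_t,\label{model}\\
&\xi_t=\min\{x\in\mathbb N_0: aA_t(x)<x+1\}.\nonumber
\end{align}
The last line is the discrete physical jump condition. It makes $\xi_t$ the integer part of $a$ times the number of absorbed particles, and it ends each cascade at the first site where this balance holds. We put $\min\emptyset=\infty$, and write
\[
T(x)=\inf\{t\ge0:\xi_t>x\},\qquad T^*=\lim_{x\to\infty}T(x)
\]
for the passage times and the explosion time. The main examples are independent walks, $c(j,k)=j$, the exclusion process, $c(j,k)=j(1-k)$, and zero-range processes, $c(j,k)=h(j)$. In general we set $h(j)=c(j,0)$. We denote by $\rho$ and $\chi$ the mean and variance of $\nu$, and by $\bar h$ the mean of $h$ under $\nu$.

For independent nearest-neighbour walks, Dembo and Tsai \cite{DT} proved that the critical barrier grows like $t^{2/3}$, with a random and discontinuous scaling limit. Blore, Flynn and Hambly \cite{BFH} obtained the same limit for independent Brownian particles. Both proofs rely on independence and on hitting probabilities for a single particle. This leaves open whether the limit is universal, and which other limits can occur. We show that it is unchanged, up to a constant, by a large class of interactions and by any jump law of finite variance. We also find the one-parameter family of limits which replaces it for heavy-tailed jumps.

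\subsection{The supercooled Stefan problem at critical density}
\label{heuristic}

This subsection is motivation, and nothing in it is used in the proofs. Suppose that $p$ has variance $\sigma^2<\infty$, and let $\bar h(V)$ be the equilibrium mean of $h$ at density $V$. The macroscopic equation associated with \eqref{model} is the nonlinear supercooled Stefan problem
\begin{align*}
\partial_tV&=\tfrac{\sigma^2}{2}\,\partial_{xx}\bar h(V),\quad x>\Lambda_t, & V(t,\Lambda_t)&=0,\\
\dot\Lambda_t&=a\,\tfrac{\sigma^2}{2}\,\partial_x\bar h(V)(t,\Lambda_t), & V(0,x)&=\rho .
\end{align*}
When $a\rho=1$ its free boundary jumps to infinity at time zero. The particle system is held back only by fluctuations: the initial mass in $[0,x]$ falls short of $\rho x$ by a random amount of order $\sqrt x$. This shortfall has to equal the mass missing from the depleted region ahead of the barrier. In a travelling wave of speed $v$ the missing mass is $\sigma^2\bar h(\rho)/(2v)$, which suggests that $v\approx x^{-1/2}$ and $\xi_t\approx t^{2/3}$.

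If $p$ has tail index $\alpha<2$, the same argument with a boundary layer of width $v^{-1/(\alpha-1)}$ would give the exponent $2/(1+\alpha)$. This is wrong. Most of the missing mass has been removed by long jumps from far ahead of the barrier, and it is proportional to
\[
\int_0^t(\xi_t-\xi_s)^{1-\alpha}\,ds .
\]
The balance therefore involves the whole past of the barrier.

\subsection{An optimal stopping formula for the limit}

Let $\mathcal C_0$ be the set of continuous functions $b:\R\to\R$ which vanish on $(-\infty,0]$. For $1<\alpha<2$ let $Z$ be the stable subordinator with $\E e^{-\lambda Z_t}=e^{-t\lambda^{2-\alpha}}$, and for $b\in\mathcal C_0$ define
\begin{equation}\label{snell}
u_b(x)=\sup_{\varsigma}\E\, b(x-Z_\varsigma),
\end{equation}
where $\varsigma$ ranges over the finite stopping times of $Z$. For $\alpha=2$ put $u_b=b_+$. In both cases set
\begin{equation}\label{Tdef}
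\cT_\alpha b(x)=\frac1{\Gamma(\alpha-1)}\int_0^x(x-y)^{\alpha-2}u_b(y)\,dy,\qquad x\ge0 .
\end{equation}
We show in Section \ref{limitsec} that $\cT_\alpha b$ is the least non-negative, non-decreasing function whose fractional derivative of order $\alpha-1$ is at least $b$. For a standard Brownian motion $B$, extended by zero to the negative half-line, define
\[
R^\alpha_t=\inf\{x\ge0:\cT_\alpha B(x)>t\}.
\]
Here the path of $B$ is held fixed in the expectation \eqref{snell}. The limit process of \cite{DT,BFH} is $R^2_{t/2}=\inf\{x:\int_0^x2B_+>t\}$.

\subsection{Main Results}

Write $\bar p(k)=\sum_{j\ge k}p(j)$. We assume that one of the following holds, and define $\alpha$ and $\kappa$ accordingly:
\begin{equation}\label{jumps}
\begin{aligned}
&\sigma^2:=\sum_kk^2p(k)<\infty, &&\alpha=2, &&\kappa=\frac{\sigma^2\bar h}{2};\\
&\bar p(k)\sim c_pk^{-\alpha}\text{ with }c_p>0, &&1<\alpha<2, &&\kappa=\frac{c_p\,\Gamma(2-\alpha)\,\bar h}{\alpha-1}.
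\end{aligned}
\end{equation}
For tails with $\alpha\le1$ the rate of absorption is infinite from the start. We also assume throughout the conditions (A1) and (A2) of Section \ref{assumptions}. These hold for exclusion and attractive zero-range processes started in equilibrium, and for independent walks started from any non-degenerate $\nu$ with all moments.

\begin{theorem}\label{main}
Suppose that $a\rho=1$. Then $T^*=\infty$ almost surely, and as $N\to\infty$,
\[
\Big(N^{-\frac{2}{2\alpha-1}}\,\xi_{Nt}\Big)_{t\ge0}\implies\Big(R^\alpha_{\kappa t/\sqrt\chi}\Big)_{t\ge0}
\]
in the Skorokhod M1 topology.
\end{theorem}

The universality class thus depends only on $\alpha$. All other features of the system enter through the constant $\kappa/\sqrt\chi$. For example, for nearest-neighbour exclusion at density $\rho$,
\[
N^{-2/3}\xi_{Nt}\implies\inf\Big\{x:\sqrt{\tfrac{1-\rho}{\rho}}\int_0^x2B(y)_+\,dy>t\Big\}.
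\]

The growth exponent passes through $1$ at $\alpha=3/2$, and the paths of the limit change character at the same point.

\begin{theorem}\label{paths}
Let $1<\alpha\le2$. The following hold almost surely.
\begin{enumerate}
\item If $\alpha>3/2$, then $R^\alpha$ is continuously differentiable, with positive derivative, on an open set of times of full Lebesgue measure.
\item If $\alpha\le3/2$, then $R^\alpha$ moves only by jumps: $R^\alpha_t=\sum_{s\le t}\Delta R^\alpha_s$ for all $t$.
\item The closure of the range of $R^\alpha$ has Hausdorff dimension $\min\{1,\alpha-\frac12\}$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} is a special case of Theorem \ref{general}, which covers the critical window and gives convergence jointly with the initial configuration. It also determines how long a slightly supercritical system survives.

\begin{theorem}\label{explosion}
Let $b(x)=\sqrt\chi B(x)-x_+$. As $a\downarrow1/\rho$,
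\[
(\rho-1/a)^{2\alpha-1}\,T^*\implies\kappa^{-1}\lim_{x\to\infty}\cT_\alpha b(x),
\]
and the limit is almost surely positive and finite.
\end{theorem}

\subsection{Related Literature}

With $a=1$ and independent nearest-neighbour walks, \eqref{model} is the frictionless growth model of \cite{DT}. That paper also treats initial configurations whose fluctuations are not of Brownian type. The Brownian version of the model goes back to Malyshev and Zamyatin \cite{MZ}. Its subcritical and critical limits are found in \cite{BFH}, its subcritical fluctuations in \cite{BFH2}, and growth rates for the deterministic problem with non-integrable data in \cite{BH}. Chayes and Swindle \cite{CS} derived the Stefan problem as the hydrodynamic limit of an exclusion process with a moving boundary. We know of no earlier critical limit for interacting particles or for long jumps.

In one-dimensional multi-particle DLA the particles overrun by the barrier are lost. That model is studied in \cite{KS,Sly}, and its critical limit, which differs from $R^2$, is due to Elboim, Nam and Sly \cite{ENS}. A planar mass-preserving model is introduced in \cite{CPZ}. Phase transitions in the tail index are known for single-particle DLA on $\Z$ \cite{AABK}, where the aggregate is disconnected and the mechanism is different.

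Several of our tools are borrowed. The idea of letting absorbed particles move on as ghosts, and of splitting the mass balance into an initial fluctuation, a dynamical fluctuation and a boundary layer, is from \cite{DT}. For interacting particles we implement it with the basic coupling \cite{Liggett}. The current is estimated by smoothing a step function, as in \cite{RV}; see \cite{Jara} for long jumps. Lemma \ref{comparison} is a maximum principle of a standard kind. The new step is a balance law for the ghosts, averaged over the positions of the barrier (Proposition \ref{balance}). It lets us work with the true barrier directly. We need neither comparison with linear barriers nor any description of the boundary layer.

\subsection{Outline of the paper}

Section \ref{setup} gives the assumptions and the coupling. Section \ref{limitsec} characterises $\cT_\alpha$ by a comparison principle. In Section \ref{generalsec} we state the general convergence theorem, sketch its proof, and deduce Theorems \ref{main} and \ref{explosion}. Theorem \ref{paths} is proved in Section \ref{pathsec}, and the general convergence theorem in Section \ref{proofsec}. Two routine proofs are given in the appendix.

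\section{Details of the particle systems}
\label{setup}

\subsection{Assumptions on the rates and the initial law}
\label{assumptions}

Occupation numbers take values in a set $E$, which is $\mathbb N_0$ or $\{0,\dots,K\}$.
\begin{itemize}
\item (A1): The function $c:E\times E\to[0,\infty)$ is Lipschitz, non-decreasing in its first argument and non-increasing in its second. It satisfies $c(0,\cdot)=0$, $c(1,0)>0$, and $c(\cdot,K)=0$ if $E$ is finite. Moreover
\begin{equation}\label{gradient}
c(j,k)-c(k,j)=h(j)-h(k).
\end{equation}
\item (A2): The law $\nu$ on $E$ has positive variance and finite moments of all orders. Either $\nu^{\otimes\Z}$ is invariant for the dynamics on $\Z$ with no barrier, or $c(j,k)=j$.
\end{itemize}
These conditions are modelled on the misanthrope processes of \cite{CT}. For exclusion, $\nu$ is Bernoulli, so $\bar h=\rho$ and $\chi=\rho(1-\rho)$. For a zero-range process we need $h$ non-decreasing with bounded increments. We may then take $\nu(j)\propto z^j/(h(1)\cdots h(j))$ for any $0<z<\sup h$, and $\bar h=z$.

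\begin{remark}
Both the monotonicity of $c$ and the gradient condition \eqref{gradient} are used in the proof. We do not treat systems without them, nor borderline jump laws such as $\bar p(k)\sim k^{-2}$.
\end{remark}

For functions on $\Z$ we write $\la f,w\ra=\sum_yf(y)w(y)$, and $|w|_n$ for the $\ell^n$ norm. The $L^n$ norm of a random variable is $\|\cdot\|_n$. Set
\[
\cL f(y)=\sum_zp(z-y)(f(z)-f(y)),\qquad e_x=\one_{(x,\infty)},\qquad q(j)=\sum_{k>|j|}\bar p(k).
\]
Then
\begin{equation}\label{Le}
\cL e_x(y)=q(y-x)-q(y-x-1)=\begin{cases}\bar p(x+1-y),&y\le x,\\-\bar p(y-x),&y>x.\end{cases}
\end{equation}
In particular $\cL e_x$ is summable with sum zero, and $|\cL e_x(y)|$ is the probability that a jump from $y$ crosses the bond $(x,x+1)$. In both cases of \eqref{jumps},
\begin{equation}\label{kernel}
\sum_kp(k)\min\{k^2/\ell,|k|\}\le C\ell^{1-\alpha},\qquad\ell\ge1 .
\end{equation}

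\subsection{Coupling with the free system}

Let $\eta$ be the system on $\Z$ with no barrier, started from $\nu^{\otimes\Z}$ with $\eta_0=\zeta_0$ on $x\ge1$. We run $\eta$ and $\zeta$ under the basic coupling. For each pair $(y,z)$, both systems make the jump from $y$ to $z$ at the smaller of their two rates, and the system with the larger rate makes it alone at the difference of the rates. Between moves of the barrier this is a system with Lipschitz rates and a fixed absorbing set, given by the standard constructions \cite{Andjel,CT,Liggett}. Restarting at each move defines it up to every time $T(x)$. From $T^*$ onwards we set $\xi=\infty$ and $\zeta=0$.

By (A1), $\eta$ can jump alone from $y$ only if $\eta(y)>\zeta(y)$, and $\zeta$ can jump alone to $y$ only if $\eta(y)>\zeta(y)$. Hence
\[
\gamma_t:=\eta_t-\zeta_t\ge0 .
\]
We call the particles of $\gamma$ ghosts. A jump of $\eta$ alone from $y$ to $z$, or of $\zeta$ alone from $z$ to $y$, is counted as a move of a ghost from $y$ to $z$. Since $c$ is monotone and Lipschitz, such moves occur at rate at most $Cp(z-y)\gamma_t(y)$.

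Let $J_t(x)$ be the net number of $\eta$-particles which have crossed the bond $(x,x+1)$ from left to right by time $t$. For $x\ge0$ the same quantity for the system \eqref{model} is $A_0(x)-A_t(x)$. Define the initial deficit $D$ and the ghost current $G$ by
\begin{equation}\label{Gdef}
\begin{aligned}
D(x)&=x/a-A_0(x),\\
G_t(x)&=J_t(x)+A_t(x)-A_0(x)=D(x)+J_t(x)+\big(A_t(x)-x/a\big).
\end{aligned}
\end{equation}

\begin{lemma}\label{ghost}
Almost surely, $G_t(x)=\sum_{y>x}\gamma_t(y)$ for all $x\ge0$ and $t<T(x)$.
\end{lemma}

This says that no ghost arrives from or escapes to infinity. The proof is in Section \ref{appghost} of the appendix. By \eqref{model} we have $aA_{T(x)}(x)\ge x+1$ and $aA_t(\xi_t)<\xi_t+1$. Lemma \ref{ghost} gives $0\le G_t(x)\le G_t(\xi_t)$ for $t<T(x)$. Substituting in \eqref{Gdef}, we obtain
\begin{align}
G_{T(x)}(x)&\ge D(x)+J_{T(x)}(x)&&\text{if }T(x)<\infty,\label{pass}\\
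0\le G_t(x)&\le D(\xi_t)+J_t(\xi_t)+1/a&&\text{if }t<T(x).\label{rest}
\end{align}

Put $v_t=h(\eta_t)-h(\zeta_t)$, so that $0\le v_t\le C\gamma_t$. By the symmetry of $p$ and \eqref{gradient}, the processes
\begin{equation}\label{mart}
J_t(x)-\int_0^t\la\cL e_x,h(\eta_s)\ra\,ds,\qquad
G_{t\wedge T(x)}(x)-\int_0^{t\wedge T(x)}\la\cL e_x,v_s\ra\,ds
\end{equation}
are martingales. To bound quadratic variations we use that, in either system, the rate of jumps from $y$ to $z$ is at most $p(z-y)h(\eta_s(y))$.

\subsection{Bounds on the free system}

The next lemma contains all that we need to know about $\eta$. It is proved in Section \ref{appfree} of the appendix.

\begin{lemma}\label{free}
For each $n\ge2$ there is a constant $C_n$ such that, for all $w\in\ell^1(\Z)$, $s\ge0$, $x\in\Z$ and $t\ge1$,
\begin{gather}
\|\la w,\eta_s-\rho\ra\|_n+\|\la w,h(\eta_s)-\bar h\ra\|_n\le C_n|w|_2,\label{static}\\
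\Big\|\sup_{s\le t}\eta_s(x)\Big\|_n\le C_nt^{\frac1n},\qquad
\Big\|\sup_{s\le t}|J_s(x)|\Big\|_n\le C_nt^{\frac1{2\alpha}+\frac1n}.\label{dynamic}
\end{gather}
\end{lemma}

\section{The limiting free boundary problem}
\label{limitsec}

In this section $b\in\mathcal C_0$ and $X>0$ are fixed. We write $\beta=\alpha-1$, $u=u_b$ and $\cT=\cT_\alpha$. For $\alpha<2$, a measure $\mu$ on $[0,\infty)$ and a test function $\phi$, let
\[
U\mu(x)=\int_{[0,x]}\frac{(x-y)^{-\beta}}{\Gamma(1-\beta)}\,\mu(dy),\qquad
U^*\phi(y)=\int_y^\infty\frac{(x-y)^{-\beta}}{\Gamma(1-\beta)}\,\phi(x)\,dx .
\]
Thus $U\mu$ is the Riemann--Liouville derivative of order $\beta$ of the distribution function of $\mu$. It is infinite at the atoms of $\mu$, and $\int\phi\,U\mu\,dx=\int U^*\phi\,d\mu$. For $\alpha=2$ put $U^*\phi=\phi$. Let $\mathcal D$ be the countable set of non-negative, compactly supported, continuous, piecewise linear functions on $\R$ with rational vertices.

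\begin{definition}
A finite measure $\mu$ on $[0,X]$ is a \emph{supersolution} if
\[
\int U^*\phi\,d\mu\ge\int\phi\,b\,dx\quad\text{for all $\phi\in\mathcal D$ supported in $(0,X)$.}
\]
It is a \emph{subsolution} if, whenever $y\in\supp\mu\cup(-\infty,0)$ and $z>y$,
\[
\int U^*\phi\,d\mu\le\max_{[y,z]}b\,\int\phi\,dx\quad\text{for all $\phi\in\mathcal D$ supported in $(y,z)$.}
\]
\end{definition}

\begin{proposition}\label{char}
The function $\cT b$ is continuous and non-decreasing, and it increases only on the set $\{u=b\}\subset\{b\ge0\}$. For $x\in[0,X]$, every subsolution satisfies $\mu([0,x])\le\cT b(x)$, and every supersolution satisfies $\mu([0,x])\ge\cT b(x)$.
\end{proposition}

For $\alpha<2$ this rests on two lemmas.

\begin{lemma}\label{comparison}
Let $\alpha<2$, and let $\mu,\mu'$ be finite measures on $[0,X]$. Suppose that $U\mu\le b$ on $\supp\mu$, and that $U\mu'\ge b$ almost everywhere in $(0,X)$. Then $\mu([0,x])\le\mu'([0,x])$ for all $x\in[0,X]$.
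\end{lemma}

\begin{proof}
Since $U\mu$ is finite on $\supp\mu$, the measure $\mu$ has no atoms. Let $m$ be its distribution function. Fix $\delta>0$, let $\vartheta_\e$ be the uniform density on $(0,\e)$, and set
\[
\tilde\mu=\mu'*\vartheta_\e+\frac{\delta}{\Gamma(\beta)}\,x^{\beta-1}dx .
\]
Its distribution function $\tilde m$ is continuous, vanishes at zero, and satisfies $\tilde m(x)\le\mu'([0,x])+C\delta$ on $[0,X]$. For small $\e$ we have, at every point of $(0,X]$,
\[
U\tilde\mu=(U\mu')*\vartheta_\e+\delta\ge b*\vartheta_\e+\delta>b .
\]
Suppose that $m-\tilde m$ has a positive maximum on $[0,X]$, first attained at $y$. Then $m(y)-m(z)>\tilde m(y)-\tilde m(z)\ge0$ for $0\le z<y$, so $y\in\supp\mu$. By Fubini's theorem,
\[
\Gamma(1-\beta)\,U\mu(y)=\frac{m(y)}{y^{\beta}}+\beta\int_0^y\frac{m(y)-m(z)}{(y-z)^{1+\beta}}\,dz,
\]
and the same formula holds for $\tilde\mu$. Hence $U\mu(y)\ge U\tilde\mu(y)>b(y)$, a contradiction. So $m\le\tilde m$, and we let $\delta\downarrow0$.
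\end{proof}

\begin{lemma}\label{representation}
Let $\alpha<2$. Then $\cT b$ is the distribution function of an atomless measure $\mu_b$ supported in $\{u=b\}$. Moreover $U\mu_b=u$ almost everywhere, and $U\mu_b\le u$ everywhere.
\end{lemma}

\begin{proof}
Stopping at once, or when $Z$ first exceeds $x$, shows that $u\ge b_+$. Clearly $u=0$ on $(-\infty,0]$, and
\begin{equation}\label{modulus}
|u(x)-u(x')|\le\sup_{z\ge0}|b(x-z)-b(x'-z)| .
\end{equation}
So $u$ and $\cT b$ are continuous. The entrance time $\varsigma^*$ of $x-Z$ into $\{u=b\}$ is finite, because this set contains $(-\infty,0]$. We use the following standard result \cite[Section 2.2]{PS}. For a Feller process with bounded continuous reward, continuous value function and finite $\varsigma^*$, the value process is a supermartingale, and it is a martingale up to $\varsigma^*$.

Write $P_tu(x)=\E u(x-Z_t)$. The supermartingale property gives $u-P_tu\ge0$. If $x$ is at distance at least $\delta$ from $\{u=b\}$, the martingale and strong Markov properties give
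\[
(u-P_tu)(x)\le\Prob(Z_t\ge\delta)\,\sup_{s\le t}\,\sup_{y\le x}\,(u-P_su)(y)=o(t)
\]
as $t\downarrow0$, uniformly for $x$ in bounded sets.

The L\'evy measure of $Z$ has tail $z^{\beta-1}/\Gamma(\beta)$. Hence for $\phi\in C_c^\infty(\R)$, as $t\downarrow0$,
\begin{align*}
\int\phi\,\frac{u-P_tu}{t}\,dx&=\int u(x)\,\frac{\phi(x)-\E\phi(x+Z_t)}{t}\,dx\\
&\to-\int u(x)\int_0^\infty\phi'(x+z)\frac{z^{\beta-1}}{\Gamma(\beta)}\,dz\,dx=-\int_0^\infty\phi'\,\cT b\,dx .
\end{align*}
Therefore the distributional derivative $\mu_b$ of $\cT b$ is non-negative and vanishes on $\{u>b\}$.

The integral of $U\mu_b$ over $[0,x]$ is the fractional integral of order $1-\beta$ of $\cT b$, which equals $\int_0^xu$ by \eqref{Tdef}. So $U\mu_b=u$ almost everywhere. Finally, Fatou's lemma gives $U\mu_b(y)\le\liminf_{x\downarrow y}U\mu_b(x)\le u(y)$ for every $y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{char}]
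Let $\alpha=2$, so that $\cT b(x)=\int_0^xb_+$. A supersolution dominates both $b\,dx$ and $0$, hence also $b_+\,dx$. For a subsolution, the choice $y<0$ shows that $\mu$ has a bounded density. Taking $y\in\supp\mu$ and $z\downarrow y$ shows that the density is at most $b$ almost everywhere on $\supp\mu$. So $\mu\le b_+\,dx$.

Let $\alpha<2$. The first assertion is contained in Lemma \ref{representation}. A supersolution satisfies $U\mu\ge b$ almost everywhere in $(0,X)$. For a subsolution and $y\in\supp\mu$, the definition gives
\[
\int_{[0,y]}\frac{(z-x)^{-\beta}}{\Gamma(1-\beta)}\,\mu(dx)\le\max_{[y,z]}b,\qquad z>y,
\]
and letting $z\downarrow y$ yields $U\mu(y)\le b(y)$. By Lemma \ref{representation}, the restriction of $\mu_b$ to $[0,X]$ can play either role in Lemma \ref{comparison}. This proves both inequalities.
\end{proof}

We also record a scaling property. The map $\cT$ is positively homogeneous, and $Z$ and $B$ are self-similar. Hence for $\lambda>0$,
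\begin{equation}\label{scaling}
(\cT B(\lambda x))_{x\ge0}\overset{d}{=}(\lambda^{\alpha-1/2}\,\cT B(x))_{x\ge0}.
\end{equation}
Since $B_+(x)\le u_B(x)\le\max_{[0,x]}B$, the variable $\cT B(x)$ is integrable and almost surely positive for $x>0$. By \eqref{scaling} it tends to infinity with $x$. So $R^\alpha$ is finite and $R^\alpha_0=0$.

\section{Convergence in the critical window}
\label{generalsec}

Let $L$ be a large length scale, and let $a=a_L$ depend on $L$ in such a way that
\[
\sqrt L\,(1/a_L-\rho)\to\theta\in\R .
\]
We extend $D$ to real arguments by $D(x)=D(\lfloor x\rfloor)$, and define
\[
t_L=L^{\alpha-1/2},\qquad b_L(x)=\frac{D(Lx)}{\sqrt L},\qquad T_L(x)=\frac{T(Lx)}{t_L},\qquad x\ge0 .
\]
By Donsker's theorem, $b_L$ converges in distribution to $b(x)=\sqrt\chi B(x)+\theta x_+$.

\begin{theorem}\label{general}
As $L\to\infty$,
\[
(b_L,T_L)\implies(b,\kappa^{-1}\cT_\alpha b)
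\]
in the topology of locally uniform convergence on $[0,\infty)$.
\end{theorem}

In particular, to leading order the motion of the barrier is a deterministic function of the initial configuration.

\begin{proof}[Proof of Theorem \ref{main}]
Take $\theta=0$ and $L=N^{2/(2\alpha-1)}$, so that $t_L=N$. Since $T(L)/t_L$ has a positive limit in distribution, $T^*=\infty$ almost surely. By the Skorokhod representation theorem we may assume that $T_L\to\kappa^{-1}\sqrt\chi\,\cT B$ almost surely. Now $\xi_{Nt}/L=\inf\{x:T_L(x)>t\}$. It follows that $\xi_{Nt}/L\to R^\alpha_{\kappa t/\sqrt\chi}$ at every continuity point of the limit, and both sides vanish at $t=0$. For non-decreasing functions this is M1 convergence \cite[Corollary 12.5.1]{Whitt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explosion}]
Take $L=(\rho-1/a)^{-2}$, so that $\theta=-1$. The limit is positive because $u_b\ge b_+$. It is finite because, by Proposition \ref{char}, $\cT b$ is constant after the last zero of $b$.

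Fix $X,S\ge1$. The sequence $D(x)+x/\sqrt L$ is a centred random walk. By Kolmogorov's inequality on dyadic blocks, with probability at least $1-C/X$ we have $D(x)\le-x/(2\sqrt L)$ for all integers $x\ge XL$. Since $t_L^{1/(2\alpha)}\le L^{3/8}$, the bound \eqref{dynamic} with $n$ large gives
\[
\sum_{x\ge L}\Prob\Big(\sup_{t\le St_L}|J_t(x)|>\frac{x}{4\sqrt L}\Big)\le C\sum_{x\ge L}\Big(\frac{L^{9/10}}{x}\Big)^n\to0 .
\]
When both bounds hold and $L$ is large, \eqref{rest} shows that $\xi_t$ takes no finite value above $XL$ for $t\le St_L$. If also $T(XL)\le St_L$, then $T^*=T(XL)$. Using Theorem \ref{general} and letting $S\to\infty$, we find
\[
\limsup_{L\to\infty}\Prob(T^*\ne T(XL))\le C/X .
\]
The result follows from Theorem \ref{general} on letting $X\to\infty$.
\end{proof}

\subsection{Sketch of the proof of Theorem \ref{general}}

Let $H(x)$ be the number of ghosts to the right of $x$ when the barrier passes $x$. On the time scale $t_L$ the free current $J$ is much smaller than $\sqrt L$. So \eqref{pass} and \eqref{rest} say, up to a small error, that $H\ge D$ everywhere and that $H=D$ where the barrier rests.

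We do not compute $H(x)$ for any single $x$. We sum it against a test function and apply \eqref{mart}. There are only about $\sqrt L$ ghosts ahead of the barrier, so the drift comes from the free system on the aggregate and just outside it, where a law of large numbers holds. For $\alpha=2$ this identifies $H$ weakly with $\kappa\,dT/dx$. For $\alpha<2$ it identifies $H$ with $\kappa$ times the derivative of order $\alpha-1$ of $T$. Every limit point of $\kappa\,dT_L$ is then both a subsolution and a supersolution, and Proposition \ref{char} applies. The details are in Section \ref{proofsec}.

\section{Paths of the limiting barrier}
\label{pathsec}

Write $u=u_B$, $m=\cT B$, $\mu=dm$ and $\mathcal K=\{x\ge0:u(x)=B(x)\}$. The closure of the range of $R^\alpha$ is $\supp\mu$, which is contained in $\mathcal K$.

\begin{lemma}\label{holder}
If $\alpha>3/2$, then $m$ is almost surely continuously differentiable. If $\alpha\le3/2$, then $m$ is almost surely locally H\"older continuous of every order less than $\alpha-1/2$.
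\end{lemma}

\begin{proof}
The case $\alpha=2$ is clear. For $\alpha<2$ this is the classical smoothing property of fractional integrals, and we recall the argument. By \eqref{modulus}, $u$ is locally H\"older continuous of every order $\lambda<1/2$. For $0<\delta\le1$,
\[
\Gamma(\beta)\big(m(x+\delta)-m(x)\big)=\int_{-\delta}^\infty\big(u(x-z)-u(x)\big)\big((z+\delta)^{\beta-1}-z^{\beta-1}\one_{\{z>0\}}\big)\,dz,
\]
since the second factor has integral zero. For bounded $x$ the first factor is $O(|z|^\lambda\wedge1)$. The range $|z|\le\delta$ contributes $O(\delta^{\beta+\lambda})$, and for $z>\delta$ the second factor is $O(\delta z^{\beta-2})$. If $\beta\le1/2$, the integral is therefore $O(\delta^{\beta+\lambda})$. If $\beta>1/2$, choose $\lambda>1-\beta$. By dominated convergence $m$ then has the continuous right derivative
\[
\frac{1-\beta}{\Gamma(\beta)}\int_0^\infty\big(u(x)-u(x-z)\big)z^{\beta-2}\,dz .\qedhere
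\]
\end{proof}

\begin{lemma}\label{null}
If $\alpha\le3/2$, then $\mathcal K$ almost surely has Lebesgue measure zero.
\end{lemma}

\begin{proof}
Fix $x>0$. The process $W(z)=B(x-z)-B(x)$ is a Brownian motion stopped at $z=x$. Put
\[
Y_t=\frac1t\int W(z)\,\Prob(Z_t\in dz)=\int_0^x\frac{\Prob(Z_t>z)}{t}\,dW(z).
\]
As $t\downarrow0$ we have $\Prob(Z_t>z)/t\to z^{\beta-1}/\Gamma(\beta)$, which is not square integrable at zero when $\beta\le1/2$. By Fatou's lemma the variance of the centred Gaussian variable $Y_t$ tends to infinity. So the event $\{\limsup_nY_{1/n}=\infty\}$ has probability at least $1/2$.

For each $\delta>0$, the part of the first integral over $z>\delta$ contributes at most $C_\delta\sup|W|$ to $Y_t$, uniformly in $t$. The event therefore lies in the germ $\sigma$-field of $W$, and it has probability one by Blumenthal's law. Taking $\varsigma=t$ in \eqref{snell} shows that $u(x)\ge B(x)+tY_t$. Hence $\Prob(x\in\mathcal K)=0$, and Fubini's theorem completes the proof.
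\end{proof}

\begin{lemma}\label{cover}
If $\alpha<2$, then $\mathcal K$ almost surely has Hausdorff dimension at most $\alpha-1/2$.
\end{lemma}

\begin{proof}
Fix $X>0$ and $0<\e\le1$. The value $u(x)$ is a Lipschitz functional of $B|_{[0,x]}$. So $\varsigma_i=\inf(\mathcal K\cap[i\e,\infty))$ is a stopping time for $B$. On the event $\{\varsigma_i\le(i+1)\e\}$, let $\mu_i=\mu(\varsigma_i+\cdot)$ on $[0,\e]$, and let $B_i=B(\varsigma_i+\cdot)-B(\varsigma_i)$. The kernel of $U$ is decreasing, so Lemma \ref{representation} gives, for almost every $x\in(0,\e)$,
\[
B(\varsigma_i+x)\le U\mu(\varsigma_i+x)\le U\mu(\varsigma_i)+U\mu_i(x)\le B(\varsigma_i)+U\mu_i(x).
\]
Thus $\mu_i$ is a supersolution for $B_i$, and $\mu([i\e,(i+2)\e])\ge\cT B_i(\e)$ by Proposition \ref{char}.

Let $\mathcal N_\e$ be the number of integers $0\le i\le X/\e$ for which $\mathcal K$ meets $[i\e,(i+1)\e]$. Summing over $i$, and using the strong Markov property and \eqref{scaling}, we get
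\[
\e^{\alpha-1/2}\,\E[m(1)]\,\E[\mathcal N_\e]\le2\,\E[m(X+2)]<\infty .
\]
By Fatou's lemma, $\mathcal K\cap[0,X]$ has finite $(\alpha-1/2)$-dimensional Hausdorff measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{paths}]
If $\alpha>3/2$, then $m$ is $C^1$. Its inverse $R^\alpha$ is $C^1$ with positive derivative on the open set $m(\{m'>0\})$, and the set $m(\{m'=0\})$ is Lebesgue null. In this case $\supp\mu$ contains an interval, so it has dimension one.

If $\alpha\le3/2$, Lemma \ref{null} shows that the intervals jumped over by $R^\alpha$ cover $[0,R^\alpha_t]$ up to a null set. This is the second assertion. Lemma \ref{holder} and the mass distribution principle give $\dim\supp\mu\ge\alpha-1/2$, and Lemma \ref{cover} gives the reverse inequality.
\end{proof}

\section{Proof of convergence in the critical window}
\label{proofsec}

Fix positive integers $X$ and $S$, and define
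\[
\tau=St_L\wedge T(XL),\qquad H(x)=G_{\tau\wedge T(x)}(x),\qquad
\mu_L=\frac{\kappa}{t_L}\int_0^\tau\delta_{\xi_s/L}\,ds .
\]
Then $\mu_L$ is a measure on $[0,X]$ with $\mu_L([0,x])=\kappa\,(T_L(x)\wedge S)$. Constants below may depend on $X$, $S$ and the test function, but not on $L$.

Fix $0<\e<1/8$. If $\alpha<2$, we also require $\e<(1-\beta)/2$. Let $\Omega_L$ be the event that, for all $0\le x\le2XL$ and $s\le St_L$,
\[
|D(x)|\le L^{1/2+\e},\qquad|J_s(x)|\le L^{2/5},\qquad\eta_s(x)\le L^\e .
\]
Recall that $t_L^{1/(2\alpha)}\le L^{3/8}$. Donsker's theorem, and a union bound using \eqref{dynamic} with $n$ large, show that $\Prob(\Omega_L)\to1$. On $\Omega_L$, Lemma \ref{ghost} and \eqref{rest} give
\begin{equation}\label{few}
\sum_{y>\xi_s}v_s(y)\le C\sum_{y>\xi_s}\gamma_s(y)\le CL^{1/2+\e},\qquad s<\tau .
\end{equation}

We shall often average the free system around the random position of the barrier. Let $w_r\in\ell^1(\Z)$ be deterministic weights, indexed by the integers $0\le r\le XL$. Bounding the value at $r=\xi_s$ by the maximum over $r$, and using \eqref{static} with $n\ge1/\e$, we have
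\begin{equation}\label{average}
\E\int_0^\tau\big|\la w_{\xi_s},h(\eta_s)-\bar h\ra\big|\,ds\le C\,t_LL^\e\max_r\big(|w_r|_1|w_r|_\infty\big)^{1/2}.
\end{equation}

The main step is the following balance law.

\begin{proposition}\label{balance}
For every $\phi\in\mathcal D$, as $L\to\infty$,
\[
L^{-3/2}\sum_{x\ge0}\phi(x/L)H(x)-\int U^*\phi\,d\mu_L\to0\quad\text{in probability.}
\]
\end{proposition}

Call a random quantity \emph{negligible} if it is $o(L^{3/2})$ in probability. Set $f_r=\sum_{x\ge r}\phi(x/L)e_x$. For $s>0$ we have $s\le T(x)$ exactly when $\xi_{s-}\le x$. Hence \eqref{mart} gives
\[
\sum_{x\ge0}\phi(x/L)H(x)=\int_0^\tau\la\cL f_{\xi_s},v_s\ra\,ds+M_\tau,
\]
where $M$ is a martingale with
\[
\E M_\tau^2\le\E\int_0^\tau\sum_{y,k}p(k)\,h(\eta_s(y))\,\big(f_{\xi_s}(y+k)-f_{\xi_s}(y)\big)^2\,ds .
\]
Since $\phi\ge0$, the increments of $f_r$ are dominated by those of $f_0$. Also
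\[
\sum_y\big(f_0(y+k)-f_0(y)\big)^2\le CL^2\min\{k^2/L,|k|\}.
\]
By \eqref{kernel}, $\E M_\tau^2\le Ct_LL^{3-\alpha}=CL^{5/2}$, so $M_\tau$ is negligible. As $L^{2-\alpha}t_L=L^{3/2}$, Proposition \ref{balance} reduces to the statement that
\begin{equation}\label{goal}
\int_0^\tau\Big(\la\cL f_{\xi_s},v_s\ra-\kappa L^{2-\alpha}\,U^*\phi(\xi_s/L)\Big)\,ds\quad\text{is negligible.}
\end{equation}
We prove this separately in the two cases of \eqref{jumps}.

\subsection{The balance law for heavy-tailed jumps}

\begin{proof}[Proof of \eqref{goal} for $\alpha<2$]
We split $\la\cL f_{\xi_s},v_s\ra$ according to whether the site $y$ lies in the aggregate.

\underline{Step 1:} Sites ahead of the barrier. Write $\phi_r(x)=\phi(x/L)\one_{\{x\ge r\}}$. By \eqref{Le},
\[
\cL f_r(y)=\sum_{k\ge1}\bar p(k)\big(\phi_r(y+k-1)-\phi_r(y-k)\big).
\]
Let $y>r$. The bracket is $O(\min\{k/L,1\})$ for $k\le y-r$, and it is bounded for all $k$. Hence
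\[
|\cL f_r(y)|\le C\big(L^{-\beta}+(y-r)^{-\beta}\big).
\]
On $\Omega_L$ we use $v_s(y)\le CL^\e$ when $y-\xi_s\le\sqrt L$, and \eqref{few} for the other sites. This gives
\[
\sum_{y>\xi_s}|\cL f_{\xi_s}(y)|\,v_s(y)\le CL^{(1-\beta)/2+\e}=o(L^{1-\beta}),\qquad s<\tau .
\]
Since $L^{1-\beta}t_L=L^{3/2}$, the time integral of this term is negligible.

\underline{Step 2:} Sites in the aggregate. Here $v_s=h(\eta_s)$. Let $w_r=\one_{(-\infty,r]}\,\cL f_r$. These weights are non-negative and uniformly bounded, and by \eqref{Le},
\[
|w_r|_1=\sum_{j\ge0}\phi\Big(\frac{r+j}{L}\Big)q(j).
\]
As $q(j)\sim c_pj^{-\beta}/\beta$, the functions $L^\beta q(\lfloor Lz\rfloor)$ converge to $c_pz^{-\beta}/\beta$ in $L^1$ on bounded subsets of $[0,\infty)$. So, uniformly in $r$,
\[
\bar h\,|w_r|_1=L^{1-\beta}\big(\kappa\,U^*\phi(r/L)+o(1)\big).
\]
By \eqref{average}, replacing $h(\eta_s)$ by $\bar h$ changes the time integral by $O(t_LL^{(1-\beta)/2+\e})$ in $L^1$, which is negligible. This proves \eqref{goal}.
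\end{proof}

\subsection{The balance law for jumps of finite variance}

In this case the drift is concentrated within a bounded distance of the barrier. Averaging in space is not enough, and we must also average in time.

\begin{proof}[Proof of \eqref{goal} for $\alpha=2$]
Now $t_L=L^{3/2}$ and $\sum_{j\in\Z}q(j)=\sigma^2/2$. Put $Q_s=q*h(\eta_s)$ and $\ell=\lceil L^{1/4}\rceil$. By \eqref{Le} and summation by parts,
\begin{equation}\label{threeterms}
\begin{aligned}
\la\cL f_r,v_s\ra={}&\phi(r/L)\,Q_s(r)-\phi(r/L)\,(q*h(\zeta_s))(r)\\
&+\sum_{x>r}\big(\phi(x/L)-\phi((x-1)/L)\big)\,(q*v_s)(x).
\end{aligned}
\end{equation}
We take $r=\xi_s$ and treat the three terms in reverse order.

\underline{Step 1:} The last term is at most
\[
\frac CL\sum_{y>r}v_s(y)+\la w_r,h(\eta_s)\ra,\qquad\text{where } w_r(y)=\frac CL\,\one_{\{y\le r\}}\sum_{r<x\le CL}q(x-y),
\]
in absolute value. The first part is $o(1)$ on $\Omega_L$, by \eqref{few}. For the second, $|w_r|_\infty\le C/L$, and
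\[
|w_r|_1\le\frac CL\sum_{1\le j\le CL}\ \sum_{i\ge j}q(i)\to0 .
\]
By \eqref{average}, the time integral of the last term is negligible.

\underline{Step 2:} For $k\ge1$ we have $q(k)\le\ell\bar p(k)+q(k+\ell)$. Since $\zeta_s$ vanishes on the aggregate and $\zeta_s\le\eta_s$,
\[
(q*h(\zeta_s))(\xi_s)\le\ell\sum_{k\ge1}\bar p(k)\,h(\zeta_s(\xi_s+k))+\sum_{k\ge1}q(k+\ell)\,h(\eta_s(\xi_s+k)).
\]
The first sum is exactly the rate at which particles jump into the aggregate. By \eqref{model} there are at most $(XL+1)/a+1$ such jumps in $[0,\tau]$. So the time integral of the first part has expectation $O(\ell L)=O(L^{5/4})$. The weights in the second sum have total mass $o(1)$ and are bounded by $q(\ell)\le C/\ell$, so \eqref{average} applies to it. Hence the time integral of the middle term of \eqref{threeterms} is negligible.

\underline{Step 3:} We claim that
\begin{equation}\label{timeaverage}
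\sup_{t\le\tau}\Big|\int_0^t\big(Q_s(\xi_s)-\kappa\big)\,ds\Big|\quad\text{is negligible.}
\end{equation}
For $0\le i<\ell$, let
\[
Y^i_t=\sum_r\int_{(0,t]}\one_{\{\xi_{s-}=r\}}\,dJ_s(r+i)
\]
be the free current through the moving bond at distance $i$ from the barrier. For $t<\tau$,
\[
Y^i_t=J_t(\xi_t+i)-\sum_{0<s\le t}\big(J_s(\xi_s+i)-J_s(\xi_{s-}+i)\big).
\]
Conservation of particles gives $J_s(x)-J_s(x+1)=\eta_s(x+1)-\eta_0(x+1)$, and the barrier travels at most $XL$ sites before $\tau$. Therefore $|Y^i_t|\le CL^{1+\e}$ on $\Omega_L$.

On the other hand, \eqref{Le} and \eqref{mart} give
\[
Y^i_t=\int_0^t\big(Q_s(\xi_s+i)-Q_s(\xi_s+i+1)\big)\,ds+M^i_t,
\]
where $M^i$ is a martingale. By Doob's inequality and \eqref{average},
\[
\E\sup_{t\le\tau}|M^i_t|^2\le4\,\E\int_0^\tau\la|\cL e_{\xi_s+i}|,h(\eta_s)\ra\,ds\le CL^{3/2+\e}.
\]
Let $\bar Q_s(r)=\ell^{-1}\sum_{0\le i<\ell}Q_s(r+i)$. The difference $Q_s(r)-\bar Q_s(r)$ is a combination of the increments $Q_s(r+i)-Q_s(r+i+1)$, $0\le i<\ell$, with coefficients in $[0,1]$. So on $\Omega_L$,
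\[
\sup_{t\le\tau}\Big|\int_0^t\big(Q_s(\xi_s)-\bar Q_s(\xi_s)\big)\,ds\Big|\le C\ell L^{1+\e}+\sum_{0\le i<\ell}\sup_{t\le\tau}|M^i_t|,
\]
which is negligible. Finally, $\bar Q_s(r)=\la w_r,h(\eta_s)\ra$ for weights $w_r\ge0$ with $|w_r|_1=\sigma^2/2$ and $|w_r|_\infty\le C/\ell$. Since $\kappa=\sigma^2\bar h/2$, the bound \eqref{average} completes the proof of \eqref{timeaverage}.

As $\xi$ is non-decreasing, the total variation of $s\mapsto\phi(\xi_s/L)$ is at most that of $\phi$. Integrating by parts and using \eqref{timeaverage}, we see that $\int_0^\tau\phi(\xi_s/L)(Q_s(\xi_s)-\kappa)\,ds$ is negligible. This proves \eqref{goal}, and with it Proposition \ref{balance}.
\end{proof}

\subsection{Identifying the limit}

\begin{proof}[Proof of Theorem \ref{general}]
Take any sequence $L\to\infty$. There are countably many choices of $X$, $S$ and $\phi$. By the Skorokhod representation theorem we may realise the systems on one probability space so that the following hold almost surely: $b_L\to b$ locally uniformly and, for every such choice, $\Omega_L$ occurs for all large $L$ and the difference in Proposition \ref{balance} tends to zero. We fix such an outcome. The rest of the argument is deterministic.

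Fix $X$, and choose $S$ with $\kappa S>\cT b(X)$. The measures $\mu_L$ have mass at most $\kappa S$. Let $\mu$ be their weak limit along a subsequence. Since $U^*\phi$ is continuous, along this subsequence
\begin{equation}\label{limitbalance}
\int U^*\phi\,d\mu=\lim_{L}\frac1L\sum_{x\ge0}\phi(x/L)\,\frac{H(x)}{\sqrt L},\qquad\phi\in\mathcal D .
\end{equation}

We first show that $\mu$ is a subsolution. For $x\ge0$ let $\pi(x)$ be the largest site in $[0,x]$ at which the barrier spends positive time before $\tau$. It exists because the barrier initially rests at zero, and it is the position of the barrier just before $\tau\wedge T(x)$. The process $G(x)$ has jumps of size one, so \eqref{rest} gives
\[
H(x)\le D(\pi(x))+L^{2/5}+1/a+1 .
\]
Let $y\in\supp\mu\cup(-\infty,0)$, and let $\phi\in\mathcal D$ be supported in $(y,z)$. If $y\in\supp\mu$, then $\mu_L$ has atoms at points converging to $y$. So in either case $\pi(x)/L\in[y-o(1),z]$, uniformly over the sites $x\ge0$ with $\phi(x/L)>0$. For these sites
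\[
H(x)/\sqrt L\le\max_{[y,z]}b+o(1).
\]
When $y<0$ the maximum is non-negative, so the absence of negative sites from \eqref{limitbalance} does no harm. Hence $\mu$ is a subsolution.

By Proposition \ref{char}, $\mu([0,X])\le\cT b(X)<\kappa S$. So for large $L$ in the subsequence we have $T_L(X)<S$, and thus $\tau=T(XL)$. Then \eqref{pass} gives
\[
H(x)\ge D(x)-L^{2/5},\qquad0\le x\le XL .
\]
By \eqref{limitbalance}, $\mu$ is also a supersolution. Proposition \ref{char} now shows that $\mu([0,x])=\cT b(x)$ on $[0,X]$.

This limit does not depend on the subsequence, and $\cT b$ is continuous. Therefore $\kappa(T_L\wedge S)\to\cT b$ uniformly on $[0,X]$. As $\cT b(X)<\kappa S$, the same holds for $\kappa T_L$. Since $X$ was arbitrary, the proof is complete.
\end{proof}

\appendix

\section{Conservation of ghosts}
\label{appghost}

\begin{proof}[Proof of Lemma \ref{ghost}]
Fix $x\ge0$. Since $\gamma_0=0$ on $(x,\infty)$, conservation of particles in a finite interval gives
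\begin{equation}\label{finitebox}
G_s(x)-G_s(z)=\sum_{x<y\le z}\gamma_s(y),\qquad z>x,\quad s<T(x).
\end{equation}
Let $g_t(y)=\E[\gamma_t(y);\,t<T(x)]$, so that $g_t\le\rho$. For $y>x$ and $t<T(x)$, the value $\gamma_t(y)$ is at most the number of ghosts that have arrived at $y$. The bound on the rates of ghost moves therefore gives
\[
g_t(y)\le\rho\one_{\{y\le x\}}+C\int_0^t(p*g_s)(y)\,ds .
\]
Let $(\Sigma_n)$ be the random walk with step law $p$. Iterating, we obtain
\[
g_t(y)\le\bar g_t(y):=\rho\sum_{n\ge0}\frac{(Ct)^n}{n!}\,\Prob(y+\Sigma_n\le x).
\]
Since $\E|\Sigma_n|\le Cn$, we have $\sum_{y>x}\bar g_t(y)<\infty$. By \eqref{Le}, the expected number of ghost moves across the bond $(z,z+1)$ up to time $t\wedge T(x)$ is at most
\[
Ct\Big(\rho\,q(z-x)+\sum_{y>x}\bar g_t(y)\,|\cL e_z(y)|\Big).
\]
This tends to zero as $z\to\infty$, by dominated convergence. Hence almost surely there are arbitrarily large $z$ with $G_s(z)=0$ for all $s\le t\wedge T(x)$. Letting $z\to\infty$ through these values in \eqref{finitebox} proves the lemma.
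\end{proof}

\section{Moment bounds for the free system}
\label{appfree}

\begin{proof}[Proof of Lemma \ref{free}]
If $\nu^{\otimes\Z}$ is invariant, both quantities in \eqref{static} are weighted sums of centred i.i.d. variables with all moments. The bound then follows from Rosenthal's inequality and $|w|_n\le|w|_2$. For independent walks $h(\eta)=\eta$, and $\la w,\eta_s\ra=\sum_yW_y$, where $W_y$ is the contribution of the particles started at $y$. These variables are independent, with $\sum_y\E W_y=\rho\sum_yw(y)$ and $\sum_y\E|W_y|^j\le C_j|w|_j^j$ for $j\ge2$. Rosenthal's inequality again gives \eqref{static}.

Let $f$ be a finite linear combination of the functions $e_x$, and let $J_t[f]$ be the same combination of the currents $J_t(x)$. Put
\[
\mathcal E(f)=\sum_kp(k)\,|f(\cdot+k)-f|_2^2 .
\]
Since $\cL f$ has sum zero, \eqref{mart} gives
\[
J_t[f]=\int_0^t\la\cL f,h(\eta_s)-\bar h\ra\,ds+M_t .
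\]
The martingale $M$ has jumps of size at most $2|f|_\infty$. By Minkowski's inequality its predictable variation satisfies $\|\la M\ra_t\|_{n/2}\le C_nt\,\mathcal E(f)$. We use the Burkholder--Rosenthal inequality \cite{LLP},
\[
\E\sup_{s\le t}|M_s|^n\le C_n\Big(\E\la M\ra_t^{n/2}+\E\sup_{s\le t}|\Delta M_s|^n\Big).
\]
Together with \eqref{static}, it gives
\begin{equation}\label{Jf}
\Big\|\sup_{s\le t}|J_s[f]|\Big\|_n\le C_n\Big(t\,|\cL f|_2+\sqrt{t\,\mathcal E(f)}+|f|_\infty\Big).
\end{equation}
The same bound holds for the increments of $J[f]$ over any time interval of length $t$.

If $w$ has finite support, then $J_s[w]=\la w,\eta_s-\eta_0\ra$, and for $t=1$ the right side of \eqref{Jf} is at most $C_n|w|_2$. Dividing $[0,t]$ into unit intervals, and using \eqref{static} at their left endpoints, we obtain
\begin{equation}\label{supw}
\Big\|\sup_{s\le t}|\la w,\eta_s-\rho\ra|\Big\|_n\le C_nt^{1/n}|w|_2,\qquad t\ge1 .
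\end{equation}
The choice $w=\one_{\{x\}}$ gives the first bound in \eqref{dynamic}.

For the second, let $\Psi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\ell=t^{1/\alpha}$ and $f(y)=\Psi((y-x)/\ell)$. Then
\begin{align*}
|f(\cdot+k)-f|_2^2&\le C\min\{k^2/\ell,|k|\},\\
|f(\cdot+k)+f(\cdot-k)-2f|_2&\le C\min\{k^2\ell^{-3/2},|k|^{1/2}\}\le C\ell^{-1/2}\min\{k^2/\ell,|k|\}.
\end{align*}
By \eqref{kernel} and the symmetry of $p$, we have $\mathcal E(f)\le C\ell^{1-\alpha}$ and $|\cL f|_2\le C\ell^{1/2-\alpha}$. So the right side of \eqref{Jf} is at most $C_n\sqrt\ell$. The function $w=e_x-f$ has finite support and $|w|_2\le\sqrt\ell$. Since
\[
J_s(x)=J_s[f]+\la w,\eta_s-\eta_0\ra,
\]
the second bound in \eqref{dynamic} follows from \eqref{Jf} and \eqref{supw}.
\end{proof}

\end{document}
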